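\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{qn}[theorem]{Question}
\numberwithin{equation}{section}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\F{\mathcal F}
\def\cT{\mathcal T}
\def\cB{\mathcal B}
\def\ep{\varepsilon}
\def\om{\omega}
\def\Bad{\mathrm{Bad}}
\title{The growth of first passage balls in hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider first passage percolation on any Cayley graph of a non-elementary hyperbolic group, with i.i.d.\ weights that have no atoms and a finite exponential moment. We prove that the random ball reaches word distance $n$ at time $\alpha n+\frac{3}{2\theta_*}\log n+O_{\P}(1)$. The last term converges, along residue classes modulo a fixed period, to a randomly shifted Gumbel law. We also prove that the volume of the ball at time $t$ is almost surely asymptotic to a positive random multiple of $e^{ht}$. Thus the limit laws of branching random walk hold on all these groups, although the model has no branching property. Finally, we show that the directional velocity cannot be constant unless the group is virtually free, in answer to a question of Basu and Mj.
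\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In first passage percolation (FPP), introduced in \cite{HW}, the edges of a graph receive independent lengths with a common law $\rho$, and one studies the resulting distance $T$. The ball $\{g:T(1,g)\le t\}$ is a basic model of random growth; for exponential weights it is the Eden model. The oldest question in the subject is how this ball grows. On $\Z^d$ the shape theorem gives the first order, and no limit law for the fluctuations is known. On a regular tree the passage times form a branching random walk, and much more is known. The volume obeys a Malthusian law \cite{Ner}. The time to reach distance $n$ has Bramson's logarithmic correction \cite{Bra,ABR,HS} and, by a theorem of A\"{\i}d\'ekon \cite{Aid}, a limit law of the type found by Lalley and Sellke \cite{LS}.

The study of FPP in hyperbolic geometry began with this question. Benjamini and Zeitouni \cite{BZ} showed that the passage time to the $n$-sphere is tight around its mean on graphs containing two disjoint copies of themselves, with hyperbolic lattices as an application. Their argument identifies neither the centering nor a limit. Benjamini and Tessera \cite{BT} constructed bigeodesics. Basu and Mj \cite{BM} proved that on a hyperbolic group a velocity exists in almost every direction, that geodesics coalesce, and that the variance is linear; see \cite{BM24,BM26} for their later work on geodesic trees. These results do not determine the growth of the ball. A sphere has exponentially many points, and the first ones to be reached lie in a large deviation regime that a fixed direction does not see.

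Let $G$ be any non-elementary hyperbolic group, with any finite generating set, and let $G_n$ be the $n$-sphere. Assume that $\rho$ has no atoms and has an exponential moment. The constants below come from the pressure
\[
\Phi(\theta)=\lim_{n\to\infty}\frac1n\log\sum_{g\in G_n}\E e^{-\theta T(1,g)}.
\]
Its zero is $h$, and $\alpha=-\Phi(\theta_*)/\theta_*$ is the maximum of $-\Phi(\theta)/\theta$. Our results are as follows.

\begin{enumerate}
\item {\bf Limit law for the front.} There are an integer $p\ge1$ and random variables $Z_0,\dots,Z_{p-1}\in(0,\infty)$ such that, as $n\to\infty$ with $n\equiv i \pmod p$,
\[
\P\Big(T(1,G_n)>\alpha n+\frac{3}{2\theta_*}\log n+x\Big)\longrightarrow \E\exp\big(-Z_ie^{\theta_*x}\big).
\]
This is the main result (Theorem \ref{t:front}). A period is natural here, since the normalized sphere sizes $|G_n|e^{-n\Phi(0)}$ already oscillate for $\Z/2*\Z/3$.

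\item {\bf Volume growth.} The quantity $e^{-ht}\#\{g:T(1,g)\le t\}$ converges almost surely and in $L^2$ to a strictly positive limit (Theorem \ref{t:volume}).

\item {\bf Rigidity of the velocity.} Basu and Mj observed that the velocity is the same in all directions for certain generating sets of free groups, and asked what this property forces on $G$ \cite[Question 9.2]{BM}. It forces $G$ to be virtually free (Theorem \ref{t:rigid}).
\end{enumerate}

The proofs for trees rest on the independence of disjoint subtrees. In a one-ended group, neighboring branches of the geodesic tree compete along infinite interfaces, and this independence is lost. For Gaussian log-correlated fields \cite{BDZ,DRZ} one can use Gaussian decompositions and comparison inequalities instead, but these are not available here.

\subsection{Outline of the paper}
Section \ref{s:prel} collects preliminaries. Section \ref{s:gates} constructs \emph{gates}, events that force geodesics through a vertex and split the passage time into independent parts. They refine the hyperplane events of \cite[Proposition 7.10]{BM}, and are related to Ahlberg's regenerations on one-dimensional graphs \cite{Ahl}. We show that gates remain frequent when the environment is tilted by $e^{-\theta T}$. In Section \ref{s:regen} this gives an exact random walk representation of first moments, in the spirit of Ornstein--Zernike theory \cite{CIV}. Section \ref{s:volume} deduces the volume theorem.

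Section \ref{s:ballot} adapts the barrier method of \cite{Bra,Aid}, and Section \ref{s:front} proves the limit law. In place of the branching property we resample a thin tube around the path to a candidate minimizer. This gives an approximate differential equation for the conditional law of the minimum, in a manner reminiscent of the Chen--Stein method. Section \ref{s:rigid} treats rigidity, following the strategy used for Green metrics in \cite{GMM}. Section \ref{s:future} lists some questions, and the appendix proves a random walk estimate.

\section{Preliminaries}\label{s:prel}

\subsection{Preliminaries on first passage percolation}
Let $\Gamma$ be the Cayley graph of $G$, of degree $D$, with word metric $d$. We write $|g|=d(1,g)$, $B(o,r)$ for closed word balls, and $B_r=B(1,r)$. An edge lies in a set of vertices if both its endpoints do. The weights $\om(e)$ are i.i.d.\ with law $\rho$ on $[0,\infty)$, and $T(y,z)$ is the least weight of a path from $y$ to $z$. Minimizing paths are called $\om$-geodesics. The $\sigma$-field generated by the edges in $B_K$ is $\F_K$.

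\medskip\noindent
{\bf Assumptions on $\rho$:} $\rho$ has no atoms, and $\int e^{cx}d\rho(x)<\infty$ for some $c>0$.
\medskip

Almost surely $\om$-geodesics exist, and distinct self-avoiding paths from a given vertex have distinct weights. The letters $c,C$ denote positive constants that may change from line to line.

\subsection{Preliminaries on hyperbolic groups}
See \cite{BH,GH} for background. Let $(y|z)_o=\frac12(d(y,o)+d(z,o)-d(y,z))$, and fix $\delta\ge1$ with $(y|z)_o\ge\min\{(y|u)_o,(u|z)_o\}-\delta$ for all vertices.

For a word geodesic $x_0,\dots,x_n$ put $\pi(y)=(y|x_n)_{x_0}$. This projection is $1$-Lipschitz and $\pi(x_i)=i$. Approximating finite sets by trees gives an integer $C_0\ge1$ with the following properties.
\begin{enumerate}
\item[(H1)] $d(y,x_i)-d(y,x_j)$ differs from $|\pi(y)-i|-|\pi(y)-j|$ by at most $C_0$.
\item[(H2)] If $\pi(y)+C_0\le i\le\pi(z)-C_0$, then $(y|z)_{x_i}\le C_0$.
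\item[(H3)] If $v$ is on a word geodesic from $y$ to $x_i$, then $|\pi(v)-i|\le|\pi(y)-i|+C_0$.
\end{enumerate}

Let $E_i^+$ be the set of edges having an endpoint $y$ with $d(y,x_{i+C_0})<d(y,x_{i-C_0})$, and let $E_i^-$ be its complement. These \emph{half-spaces} depend only on the two vertices $x_{i\pm C_0}$. By (H1), the inequality holds if $\pi(y)\ge i+C_0$ and fails if $\pi(y)\le i-C_0$. In particular $E_j^+\subset E_i^+$ for $j\ge i+2C_0$. The edges of the geodesic in $E_i^+$ are exactly those after $x_i$.

The next lemma is the usual lower bound on the Floyd length of a path.

\begin{lemma}\label{l:floyd}
There are $\kappa,c>0$ such that $\sum_{v\in\gamma}e^{-\kappa d(v,o)}\ge c$ for every path $\gamma$ from $y$ to $z$ and every $o$ with $(y|z)_o\le C_0$.
\end{lemma}
\begin{proof}
Let $\kappa=\log2/(2\delta)$ and $q(y,z)=e^{-\kappa(y|z)_o}$. Then $q(y,z)\le2\max\{q(y,u),q(u,v),q(v,z)\}$. Split a chain into one link and two subchains, each carrying at most half of the sum of $q$ over the links. Induction gives $q(v_0,v_m)\le2\sum_i q(v_i,v_{i+1})$. For adjacent vertices, $(v|v')_o\ge d(v,o)-1$.
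\end{proof}

We use two more known facts. By Cannon's theorem \cite{Can}, a finite deterministic automaton accepts a prefix-closed set of geodesic words, exactly one for each $g\in G$. We denote the corresponding path by $1=g_0,g_1,\dots,g_{|g|}=g$. By \cite[Lemma 2.4]{Gou}, there is $C_1$ such that for all $g,g'\in G$ one can choose $f\in B_{C_1}$ with
\begin{equation}\label{e:ext}
|gfg'|\ge|g|+|g'|.
\end{equation}
Then $g$ is at bounded distance from a word geodesic from $1$ to $gfg'$. Hence $(g,g')\mapsto gfg'$ has uniformly bounded multiplicity on $G_m\times G_n$.

\subsection{The pressure}
For $\theta\ge0$ let $\Xi_n(\theta)=\sum_{g\in G_n}\E e^{-\theta T(1,g)}$.

\begin{lemma}\label{l:pressure}
The limit $\Phi(\theta)=\lim\frac1n\log\Xi_n(\theta)$ exists, and $\Xi_n(\theta)\le C(\theta)e^{n\Phi(\theta)}$. The function $\Phi$ is convex and strictly decreasing, with a zero $h>0$. The function $-\Phi(\theta)/\theta$ attains a positive maximum $\alpha$ at some $\theta_*\in(h,\infty)$.
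\end{lemma}
\begin{proof}
Put $\psi(g)=\E e^{-\theta T(1,g)}$. The triangle inequality and the Harris inequality give $\psi(gg')\ge\psi(g)\psi(g')$. Hence $\Xi_{n+1}\le C\Xi_n$ and, by \eqref{e:ext}, $\Xi_m\Xi_n\le C\Xi_{m+n}$. Fekete's lemma gives the limit and the bound, and $\Phi$ is convex as a limit of convex functions.

Let $\hat\rho(\theta)=\int e^{-\theta x}d\rho$ and $a_*=\min\operatorname{supp}\rho$. Using one path for each $g$ gives $\Phi(\theta)\ge\Phi(0)+\log\hat\rho(\theta)$, where $\Phi(0)>0$. Summing over all self-avoiding paths gives $\Phi(\theta)\le\log(D\hat\rho(\theta))$ for large $\theta$. As $\rho$ has no atom at $a_*$, we have $e^{\theta a_*}\hat\rho(\theta)\to0$. So $\Phi$ tends to $-\infty$, and is strictly decreasing by convexity. Moreover $-\Phi(\theta)/\theta$ tends to $-\infty$ at $0$, exceeds $a_*$ for large $\theta$, and tends to $a_*$ at infinity. The remaining claims follow.
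\end{proof}

We fix such a $\theta_*$. Its uniqueness is a consequence of Theorem \ref{t:front}.

\subsection{Regular environments}
Fix
\[
\Lambda=7\big((\theta_*+1)\E\om(e)+1\big)+12\log(De^{\alpha\theta_*})+1,
\]
and numbers $0<a_1<a_2<a_3<a_4$ with $\rho[a_1,a_2]>0$ and $\rho[a_3,a_4]>0$. Let $a\in(0,a_1)$ be small.

\begin{defn}
A set $E$ of edges is {\bf $R$-regular at $o$} if for each integer $r\ge R$:
\begin{enumerate}
\item[(R1)] every edge of $E$ in $B(o,r)$ has weight at most $r^2$;
\item[(R2)] every self-avoiding path of $r$ edges starting in $B(o,r)$ contains at most $r/4$ edges of $E$ of weight less than $a$.
\end{enumerate}
\end{defn}

Let $\Bad(o,r)$ be the event that (R1) or (R2) fails, at the single scale $r$, for the set of all edges. It depends only on the edges in $B(o,2r)$, and its probability is at most $CD^{r}e^{-cr^2}+D^{2r+1}2^r\rho[0,a)^{r/4}$. We fix $a$ so small that
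\begin{equation}\label{e:bad}
\P(\Bad(o,r))\le e^{-\Lambda r}\quad\text{for all large }r.
\end{equation}

\begin{lemma}\label{l:pin}
Let $R\ge2$, and let $E_1,E_2$ be $R$-regular at $o$. Let $\gamma$ be an $\om$-geodesic from $y$ to $z$. Suppose that $E_1\cup E_2$ contains $\gamma$ and all word geodesics from vertices of $\gamma$ to $o$.
\begin{enumerate}
\item[(a)] For $r\ge R$, a subpath of $\gamma$ with both ends in $B(o,r)$ has at most $Cr^3$ edges.
\item[(b)] If $d(o,o')\le R$ and $(y|z)_{o'}\le C_0$, then $d(o',\gamma)\le C\log R$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a) we may take $r$ to be an integer. Comparison with the route through $o$ shows that the subpath has weight at most $2r^3$. If it has $\ell\ge r$ edges, its weight is at least $a\ell/2$. This proves (a). So at most $C(r+R)^3$ vertices of $\gamma$ lie within distance $r$ of $o'$. Lemma \ref{l:floyd} gives $c\le\sum_{r\ge d(o',\gamma)}(r+R)^3e^{-\kappa r}$, and (b) follows.
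\end{proof}

\section{Gates}\label{s:gates}

In this section we construct exact cut points for $\om$-geodesics and show that they are abundant under exponential tilting. Let $L$ be a multiple of $4$, large in terms of all the constants chosen so far.

A \emph{site} of a word geodesic $x_0,\dots,x_n$ is a positive multiple $i$ of $12L$ with $i+6L\le n$. Its \emph{block} is the path $x_{i-6L},\dots,x_{i+6L}$, and its \emph{track} is $x_{i-L},\dots,x_{i+L}$. Its \emph{half-slabs} are
\[
\Sigma_i^-=E^+_{i-5L}\cap E_i^-,\qquad\Sigma_i^+=E_i^+\cap E^-_{i+5L}.
\]
They depend only on the block, and all the half-slabs along the geodesic are pairwise disjoint. The union $\Sigma_i^-\cup\Sigma_i^+$ contains the \emph{core} of the site, the set of edges in $B(x_i,4L)$.

\begin{defn}
The half-slab $\Sigma_i^\pm$ is a {\bf half-gate} if:
\begin{enumerate}
\item[(G1)] its track edges have weights in $[a_1,a_2]$, and its other core edges have weights in $[a_3,a_4]$;
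\item[(G2)] its edges outside the core form a $4L$-regular set at $x_i$.
\end{enumerate}
The site is a {\bf gate} if both half-slabs are half-gates.
\end{defn}

These events are independent for distinct half-slabs, and their probabilities are bounded away from $0$ and $1$. A half-gate is itself $4L$-regular at $x_i$. We say that $y$ is \emph{left} of the site $i$ if $\pi(y)\le i-L$, or if $y=x_j$ with $j\le i$. \emph{Right} is defined symmetrically.

\begin{lemma}\label{l:gate}
Let $i$ be a gate, with $y$ left of it and $z$ right of it. Then the $\om$-geodesic from $y$ to $z$ passes through $x_i$. It uses only edges of $E_i^-$ before $x_i$ and only edges of $E_i^+$ afterwards.
\end{lemma}
\begin{proof}
First, the $\om$-geodesic between two track vertices follows the track. Indeed, consider a self-avoiding path between track vertices $x_j,x_{j'}$ that uses no track edge. It has at least $|j-j'|$ edges, and if it leaves the core then its first $3L$ edges are in the core. So its weight is at least $a_3|j-j'|$, whereas the track costs at most $a_2|j-j'|$.

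Now let $\gamma$ be the $\om$-geodesic from $y$ to $z$, and suppose that $y$ is not on the track. Stop $\gamma$ when it first reaches $\{\pi\ge i-L/4\}$, and let $\gamma'$ be the portion since the last visit to $\{\pi\le i-L\}$. By (H2) and (H3), Lemma \ref{l:pin} applies to $\gamma'$, with the two half-gates, $o=x_i$ and $R=4L$. So $\gamma'$ has vertices within $C\log L$ of $x_{i-3L/4}$ and of $x_{i-L/2}$, where $C$ does not depend on $L$. If $\gamma'$ avoided the track, its weight between these vertices would be at least $a_3(L/4-2C\log L)$. The route along the track costs at most $a_2L/4+2a_4C\log L$, which is smaller.

Hence $\gamma$ reaches a track vertex $x_j$, $j\le i$, while staying in $\{\pi\le i-L/4+1\}$, and so uses only edges of $E_i^-$ up to that point. If $y$ is on the track, take $x_j=y$. The same argument from the other end gives a later track vertex $x_{j'}$, $j'\ge i$, after which $\gamma$ stays in $E_i^+$. Between $x_j$ and $x_{j'}$ it follows the track.
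\end{proof}

\begin{lemma}[Mass gap]\label{l:gap}
Uniformly over $\theta\in[0,\theta_*+1]$ and word geodesics $x_0,\dots,x_n$,
\[
\E\big[e^{-\theta T(x_0,x_n)};\text{ no site is a gate}\big]\le Ce^{-cn}\,\E e^{-\theta T(x_0,x_n)}.
\]
\end{lemma}
\begin{proof}
Write $T=T(x_0,x_n)$, and let $\P^\theta$ be the probability measure with density proportional to $e^{-\theta T}$. By Jensen's inequality this density is at most $e^{\theta n\E\om(e)}$.

There are $m\ge n/(12L)-2$ sites. Call a site tame if (G2) holds in both its half-slabs. Under $\P$, sites fail to be tame independently, each with probability at most $4e^{-4\Lambda L}$. So fewer than half of them are tame with probability at most $(4e^{-2\Lambda L})^m\le Ce^{-\Lambda n/7}$. By the choice of $\Lambda$, this event has $\P^\theta$-probability at most $Ce^{-n}$.

A core has at most $C$ edges. Replacing its weights by any weights satisfying (G1) increases $T$ by at most $Ca_4$. So, given all the other edges, (G1) holds throughout this core with $\P^\theta$-probability at least some $c>0$. Tameness does not depend on any core. Given that half the sites are tame, the $\P^\theta$-probability that there is no gate is therefore at most $(1-c)^{m/2}$.
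\end{proof}

\section{Regeneration}\label{s:regen}

We now sum over the group and obtain a random walk with i.i.d.\ steps.

\subsection{Pieces and their weights}
Consider the accepted path of $g$ and a site $i$. By (H2), if $\pi(y)\ge i+C_0$, then word geodesics from $1$ to $y$ pass within a distance $C_2=C_2(\delta)$ of $g_i$. For such $y$,
\begin{equation}\label{e:word}
|y|=\min_{u\in B_{C_2}}\big(|g_iu|+d(g_iu,y)\big).
\end{equation}
The \emph{type} of the site consists of the state of the automaton at $g_{i-6L}$, the letters of the block, and the function $u\mapsto|g_iu|-i$ on $B_{C_2}$. There are finitely many types, and we keep only those that occur. The type determines which letters may follow. By \eqref{e:word}, the type and these letters determine all later types, and also $|y|-i$ for $y$ as above.

Cut the path at its gates $i_1<\dots<i_k$. We attach to the resulting \emph{pieces} the edge sets
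\[
E_{i_1}^-,\quad E_{i_1}^+\cap E_{i_2}^-,\quad\dots,\quad E_{i_k}^+,
\]
which partition the edges of $\Gamma$. If there is no gate, there is one piece and it gets all the edges. The event that the gates are exactly $i_1,\dots,i_k$ is an intersection of independent events, one for each piece: the piece has a half-gate at each cut end, and no gate in its interior. On this event, Lemma \ref{l:gate} shows that passage times between vertices of the path add up across gates, and that within a piece they can be computed in its edge set.

We regard a piece, up to translation, as its word, the types at its cut ends, and a configuration on its edge set satisfying the event above. Let $\ell$ be its word length, and $\tau$ the passage time between its ends within its edge set. For parameters $(\theta,\phi)$, the \emph{weight} on pieces is the measure
\[
e^{-\theta\tau-\phi\ell}\times(\text{counting measure on words and types})\times\P .
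\]
The preceding discussion proves the following {\bf product formula}. Under the measure $\sum_g\E[e^{-\theta T(1,g)-\phi|g|};\,\cdot\,]$, the sequence of pieces is distributed according to the product of the weights, over all finite sequences in which adjacent types match.

We record a crude bound. Consider strings of consecutive pieces of total length $\ell$, and for each word an event of $\P$-probability at most $q$. Since $\tau\ge0$, the strings on which this event occurs have total weight at most
\begin{equation}\label{e:crude}
C(De^{|\phi|})^\ell q .
\end{equation}

\subsection{Independent steps}
We shall \emph{mark} certain types, and call a gate of marked type a \emph{regeneration}. Cutting only at regenerations divides the path into \emph{segments}: a head, some steps and a tail, or a single segment if there is no regeneration. The \emph{size} of a string of pieces is its word length plus the total $\om$-weight of its own portion of the path $(g_j)$. In particular $\tau$ is at most the size.

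\begin{prop}\label{p:regen}
Let $\theta\in(0,\theta_*]$ and $\phi=\Phi(\theta)$. One can mark a nonempty set of types so that the following hold.
\begin{enumerate}
\item[(a)] All regenerations of a path have the same type. For each marked type $s$, the weight on steps from $s$ to $s$ is a probability measure $P_s$, under which $\tau$ has no atoms.
\item[(b)] The segments of size at least $\Delta$ have total weight at most $Ce^{-c\Delta}$.
\item[(c)] If $\theta=\theta_*$, then $E_s\tau=\alpha E_s\ell$ for every marked $s$.
\end{enumerate}
\end{prop}

The care needed with several components of the automaton is familiar from \cite{CF,Gou}.

\begin{proof}
By Lemma \ref{l:gap}, for $\theta'\in(0,\theta_*+1)$ the pieces of length $\ell$ have total $(\theta',\phi')$-weight at most $Ce^{-(c+\phi')\ell}\Xi_\ell(\theta')$. So the total weight of all pieces is finite on a neighborhood of $(\theta,\Phi(\theta))$. Let $\mathsf A(\theta',\phi')$ be the matrix of total weights of pieces from one type to another. Its entries are analytic on this neighborhood. The product formula gives
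\begin{equation}\label{e:series}
\sum_n\Xi_n(\theta')e^{-\phi'n}=\mathsf O+\mathsf I\sum_{k\ge0}\mathsf A^k\,\mathsf J .
\end{equation}
Here $\mathsf O$ accounts for paths without gates, and the vectors $\mathsf I,\mathsf J$ for first and last pieces. These vectors have positive entries. The left side has abscissa of convergence $\Phi(\theta')$, so $\mathsf A(\theta',\Phi(\theta'))$ has spectral radius $1$.

Call an irreducible class of $\mathsf A(\theta,\Phi(\theta))$ critical if its spectral radius is $1$, and mark one type in each critical class. By Perron--Frobenius theory, deleting the marked types leaves a matrix of spectral radius less than $1$, and this persists for nearby parameters. Hence the lengths of segments have exponential tails. Together with \eqref{e:crude} and the exponential moment of $\rho$, this gives (b).

The total weight $f_s(\theta',\phi')$ of first returns to a marked type $s$ is analytic near $(\theta,\Phi(\theta))$ and equals $1$ there. If one critical class could be reached from another, the right side of \eqref{e:series} at $\theta'=\theta$ would be at least $c(\phi'-\Phi(\theta))^{-2}$ as $\phi'\downarrow\Phi(\theta)$. By Lemma \ref{l:pressure} the left side is at most $C(\phi'-\Phi(\theta))^{-1}$, so this is impossible. Finally, $\tau$ is the weight of one of countably many paths, so it has no atoms. This proves (a).

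For (c), we first show that $v_s=E_s\tau/E_s\ell$ does not depend on $s$. Let $s,s'$ be marked and let $\zeta>0$. Let $p$ be a common multiple of the periods of the laws of $\ell$ under the $P_s$. By the renewal theorem and the law of large numbers, for large $m\in p\Z$ the strings of $s$-steps with length $m$ and passage time within $\zeta m$ of $v_sm$ have weight at least $c$. Here $c$ does not depend on $\zeta$. Extend the word of such a string to include the whole of its two end blocks, obtaining an element $g$. Require also that the two outer half-slabs be half-gates, which costs a constant factor. Do the same for $s'$ and length $n-m$, obtaining $g'$, and place the second word at $gf$, with $f$ from \eqref{e:ext}.

The first event involves only edges with endpoints in $\{y:(y|1)_g\ge L-C\}$. The second involves only edges with endpoints in $\{y:(y|gfg')_g\ge L-C\}$. Here $C$ does not depend on $L$. These sets are disjoint because $(1|gfg')_g\le C_1$, so the two events are independent. By \eqref{e:ext}, the second path is right of all gates of the first, and the first is left of all gates of the second. So by Lemma \ref{l:gate}, $T(1,gfg')$ is the sum of the two passage times and of three connecting times over bounded distances. Each edge of the connecting portions of the concatenated path is either in an outer half-gate or independent of both events. The connecting times are therefore bounded with conditional probability at least $\frac12$. Since $(g,g')\mapsto gfg'$ has bounded multiplicity,
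\[
\sum_{n\le|u|\le n+C}\E\big[e^{-\theta T(1,u)};\ |T(1,u)-v_sm-v_{s'}(n-m)|\le2\zeta n\big]\ge c\,e^{n\Phi(\theta)}
\]
for large $m,n-m\in p\Z$, with $c$ independent of $\zeta$. Suppose $v_s\ne v_{s'}$. Take $m=jn/k$ for $0<j<k$, with $\zeta$ so small that the corresponding ranges of $T$ are disjoint. Summing over $j$ contradicts Lemma \ref{l:pressure} when $k$ is large.

So all the $v_s$ have a common value $v$. Near $\theta_*$, the function $\Phi$ is the maximum of the analytic solutions $\phi_s$ of $f_s(\theta',\phi_s(\theta'))=1$. They all have value $\Phi(\theta_*)$ and derivative $-v$ at $\theta_*$. Hence $\Phi'(\theta_*)=-v$. Since $\Phi(\theta')+\alpha\theta'$ is minimal at $\theta_*$, we get $v=\alpha$.
\end{proof}

\section{Volume growth}\label{s:volume}

Let $N(t)=\#\{g:T(1,g)\le t\}$.

\begin{theorem}\label{t:volume}
There is a random variable $Y\in(0,\infty)$ such that $e^{-ht}N(t)\to Y$ almost surely and in $L^2$.
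\end{theorem}

\begin{proof}
\emph{The conditional mean.} Apply Proposition \ref{p:regen} with $\theta=h$ and $\phi=0$. For a marked type $s$, let $\chi_s(u)$ be the integral of $e^{-h(u-\tau)}1_{\tau\le u}$ over strings made of $s$-steps followed by a tail, where $\tau$ is the total passage time. By the key renewal theorem, $\chi_s$ is bounded and tends to some $c_s>0$ as $u\to\infty$.

Cut each path at its first regeneration at a position at least $K+12L$, and call the part before it the \emph{long head}. Its edge set contains the edges of $B_K$. Let $H_{K,s}$ be the $\F_K$-conditional weight of long heads ending in type $s$. By the product formula,
\begin{equation}\label{e:mean}
e^{-ht}\E[N(t)\mid\F_K]=\sum_s\int\chi_s(t-\tau)\,dH_{K,s}+\mathrm{Rem}_K(t),
\end{equation}
where the last term comes from paths with no such regeneration. These paths and the long heads have at most $K+2$ segments. So Proposition \ref{p:regen}(b) gives
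\begin{equation}\label{e:rem}
\E\,\mathrm{Rem}_K(t)+\E H_{K,s}(\tau\ge t/2)\le C^{K+1}e^{-ct}.
\end{equation}
Thus $\E N(t)\le Ce^{ht}$, and \eqref{e:mean} converges in $L^1$ to $Y_K=\sum_sc_s\|H_{K,s}\|$, where $\|\cdot\|$ is total mass. Being a limit of conditional expectations, $(Y_K)$ is a martingale. It is nonnegative with positive mean. Let $Y$ be its almost sure limit.

\emph{The conditional variance.} Let $D_z$ be the number of $g$ with $T(1,g)\le t$ whose $\om$-geodesic from $1$ passes through $z$. Resampling an edge can decrease $N(t)$ only if it is the last edge of the geodesic to some $z$, and then by at most $D_z$. The Efron--Stein inequality gives
\[
\E\operatorname{Var}(N(t)\mid\F_K)\le\sum_{|z|\ge K}\E D_z^2 .
\]
Condition on the set of vertices reached before $z$ and on the weights of the edges touching it. This determines $T(1,z)$ and leaves the other weights i.i.d. Geodesics use only these other edges after $z$. So $D_z$ is conditionally dominated by an independent copy of $N$ at time $t-T(1,z)$.

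Let $S(t)=\sup_{u\le t}e^{-2hu}\E N(u)^2$. It is finite by \eqref{e:bad}, because $\Lambda>2\log D$. Since $\Phi(2h)<0$, we obtain
\begin{equation}\label{e:var}
e^{-2ht}\,\E\operatorname{Var}(N(t)\mid\F_K)\le S(t)\sum_{n\ge K}\Xi_n(2h)\le Ce^{-cK}S(t).
\end{equation}
Considering the last visit of a path to $B_K$ gives $\E[N(t)\mid\F_K]\le|B_K|\,\E N(t)$. With one large $K$ we get $S(t)\le C+S(t)/2$. So $S$ is bounded, and \eqref{e:var} yields $e^{-ht}N(t)\to Y$ in $L^2$.

\emph{Almost sure convergence.} Fix $\eta>0$, let $t$ run through the multiples of $\eta$, and take $K=\lceil\sqrt t\,\rceil$. By \eqref{e:mean}--\eqref{e:var} and the Borel--Cantelli lemma, $e^{-ht}N(t)-Y_K\to0$ almost surely. As $N$ is monotone and $\eta$ is arbitrary, convergence holds along all $t$.

Finally, balls around different centers are nested after a finite change of radius, so the event $\{Y>0\}$ is $G$-invariant. The action of $G$ on the weights is ergodic and $\E Y>0$. Hence $Y>0$ almost surely.
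\end{proof}

\section{Ballot estimates}\label{s:ballot}

In this section and the next, $\theta=\theta_*$ and $\phi=-\alpha\theta$. We let $p$ be a common multiple of the periods of the step lengths. For a small slope $\ep$, put
\[
V(u)=\theta\big(T(1,u)-\alpha|u|\big),\qquad W(u)=V(u)-\ep|u|,\qquad M_n=\min_{G_n}V-\tfrac32\log n .
\]
The product formula describes the measure
\[
Q_m(\,\cdot\,)=\sum_{g\in G_m}\E[e^{-V(g)};\,\cdot\,].
\]
By Proposition \ref{p:regen}, the increment $X=\theta(\tau-\alpha\ell)$ of $V$ over a step is centered and has no atoms, and both $X$ and $\ell$ have exponential tails. For i.i.d.\ steps of a given marked type, let $J_k=\sum_{j\le k}\ell_j$ and $S_k=\sum_{j\le k}(X_j-\ep\ell_j)$. Define
\[
\Pi_m(y,I)=\sum_{k\ge0}P\big(J_k=m,\ y+S_j\ge0\text{ for all }j\le k,\ y+S_k\in I\big).
\]

\begin{lemma}\label{l:walk}
\begin{enumerate}
\item[(a)] Uniformly in small $|\ep|$ and $y,y'\ge0$,
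\[
\Pi_m(y,[0,y'])\le C(1+y)^3(1+y')^3(m+1)^{-3/2}.
\]
\item[(b)] Let $m\to\infty$ in a residue class modulo $p$, with $\ep\sqrt m\to0$ and $y_m\to y>0$. Then $m^{3/2}\Pi_m(y_m,\cdot)$ converges vaguely to a measure without atoms, which depends only on $y$ and the class. For the class of $0$, the limit charges every interval in $(0,\infty)$.
\end{enumerate}
\end{lemma}

The proof is in Appendix \ref{s:app}. For $y\ge1$, let $\cB_y$ be the event that $W(g)\le y$ and that $W(g_j)\ge-y$ at every regeneration $j$ of $g$.

\begin{lemma}\label{l:ballot}
For $0\le i\le m$, $y\ge1$ and $r\ge1$:
\begin{enumerate}
\item[(a)] $Q_m(\cB_y,\ W(g_i)\le y)\le Cy^{12}(i+1)^{-3/2}(m-i+1)^{-3/2}$;
\item[(b)] $Q_m(\cB_y,\ \Bad(g_i,r))\le Cy^{12}(m+1)^{-3/2}e^{-cr}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Fix the head, the tail and the segment containing $i$, some of which may coincide. Let $\Delta$ be their total size, so that $W$ varies by at most $C\Delta$ along them. There are at most $\Delta+1$ choices for the position of $i$ in its segment. The other steps form two runs, possibly empty, of lengths at least $i-\Delta$ and $m-i-\Delta$. Each run stays above $-y$, and starts and ends below $y+C\Delta$. By Lemma \ref{l:walk}(a) they contribute at most
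\[
C(y+\Delta)^{12}(1+\Delta)^3(i+1)^{-3/2}(m-i+1)^{-3/2}.
\]
Now integrate over the fixed segments, using Proposition \ref{p:regen}(b).

(b) By (a) with $i=0$, we may assume that $r$ is large. Let the \emph{chunk} be the string of segments that meet $[i-3r,i+3r]$. Its edge set contains the edges of $B(g_i,2r)$. Consider chunks of length $\ell$ and size in $[\Delta,\Delta+1)$ on which $\Bad(g_i,r)$ occurs. We have three bounds on their total weight.
\begin{itemize}
\item If $\ell\le12r$, it is at most $Ce^{-r}$, by \eqref{e:bad}, \eqref{e:crude} and the choice of $\Lambda$.
\item If $\ell\ge12r$, it is at most $Ce^{-c\ell}$, since the first and last segments of the chunk cover half its length.
\item It is always at most $C^\ell e^{-c\Delta}$, by \eqref{e:crude}.
\end{itemize}
Together these give the bound $Ce^{-c(r+\ell+\Delta)}$.

Fix the chunk, its position, the head and the tail, and let $\Delta'$ be their total size. Deleting the chunk joins the remaining steps into one run of length at least $m-\Delta'$. This run stays above $-y-C\Delta'$, and starts and ends below $y+C\Delta'$. Apply Lemma \ref{l:walk}(a) and integrate as before.
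\end{proof}

From now on we fix $x\in\R$, take $n$ large, and set
\[
\ep=\frac{\frac32\log n+x}{n},\qquad d_j=1+\min(j,n-j).
\]
Thus $M_n=x+\min_{G_n}W$. Constants may depend on $x$. By concavity of the logarithm,
\begin{equation}\label{e:slope}
e^{\ep j}\le C(j+1)^{3/2}\qquad(0\le j\le n).
\end{equation}
On $\{W(g)\le1\}$ we have $e^{V(g)}\le Cn^{3/2}$. So Lemma \ref{l:ballot} gives
\begin{align}
\sum_{g\in G_n}\P\big(\cB_y,\ W(g)\le1,\ W(g_j)\le y\big)&\le Cy^{12}d_j^{-3/2},\label{e:low}\\
\sum_{g\in G_n}\P\big(\cB_y,\ W(g)\le1,\ \Bad(g_j,r)\big)&\le Cy^{12}e^{-cr}.\label{e:irr}
\end{align}

\begin{lemma}\label{l:tail}
\begin{enumerate}
\item[(a)] For $y\ge0$ and $0\le m\le n$, both $\P(M_n\le-y)$ and $\P(\min_{G_m}W\le-y)$ are at most $Ce^{-y/2}$.
\item[(b)] $\displaystyle\lim_{b\to\infty}\limsup_{n\to\infty}\P\big(\exists g\in G_n:\ W(g)\le1,\ \min_jW(g_j)<-b\big)=0$.
\end{enumerate}
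\end{lemma}
\begin{proof}
For $y\ge1$ let $\beta_j=y+3\log d_j$. We count the vertices $u\in G_j$, $j\le n$, with $W(u)<-\beta_j$ and $W(u_i)\ge-\beta_i$ for all $i<j$. Split according to the index $i<j$ that minimizes $W(u_i)$. Then $\cB_{\beta_i}$ holds for $u$, and $W(u_i)\le0$. By Lemma \ref{l:ballot}(a), the expected number of such $u$ is at most
\[
Ce^{\ep j-\beta_j}\sum_{i<j}\beta_i^{12}(i+1)^{-3/2}(j-i+1)^{-3/2}\le C\beta_j^{12}e^{-\beta_j}\le Ce^{-y/2}d_j^{-3/2}.
\]
We used \eqref{e:slope} and $\beta_i\le\beta_j+3\log(1+\min(i,j-i))$. Summing over $j$,
\begin{equation}\label{e:curve}
\P\big(\exists u\in B_n:\ W(u)<-\beta_{|u|}\big)\le Ce^{-y/2}.
\end{equation}
With $x=0$ this gives the first bound in (a) for large $n$. It extends to all $n\ge1$ because $V\ge-\theta\alpha n$ on $G_n$. The second bound follows from the first and \eqref{e:slope}.

For (b), split according to the index $j$ that minimizes $W(g_j)$. Off the event in \eqref{e:curve} it satisfies $\beta_j>b$. By \eqref{e:low} the probability in (b) is at most $Ce^{-y/2}+C\sum_{j:\beta_j>b}\beta_j^{12}d_j^{-3/2}$. Let $b\to\infty$ and then $y\to\infty$.
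\end{proof}

\section{The limit law for the front}\label{s:front}

We can now state and prove the main theorem.

\begin{theorem}\label{t:front}
There are functions $Z_0,\dots,Z_{p-1}$ of the weights, almost surely in $(0,\infty)$, with the following property. For every $x\in\R$ and every event $\mathcal E$, as $n\to\infty$ with $n\equiv i\pmod p$,
\[
\P\Big(\mathcal E\cap\Big\{T(1,G_n)>\alpha n+\frac3{2\theta_*}\log n+x\Big\}\Big)\longrightarrow\E\big[\exp(-Z_ie^{\theta_*x});\,\mathcal E\big].
\]
\end{theorem}

Equivalently, $1_{\{M_n>x\}}\to\exp(-Z_ie^x)$ weakly in $L^2$. The idea is that a point $g$ is the minimizer when it beats the points near it and also the rest of the sphere. Given $\F_K$, these two requirements are almost independent. The first has intensity proportional to $e^x\,dx$. The second has probability close to
\[
F_n(x)=\P(M_n>x\mid\F_K).
\]
So $F_n$ nearly solves $F'=-Ze^xF$.

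Fix $x\in\R$, $\eta\in(0,1]$ and $b\ge1$; constants may now depend on these. The integer $n$ tends to infinity in a fixed residue class, and sums over $g$ run over $G_n$. We write $o_K(1)$ for a quantity that tends to $0$ when first $n\to\infty$ and then $K\to\infty$. For random quantities this refers to the $L^1$ norm. Let $k=k(K)\ge K$ be an integer, to be chosen in Lemma \ref{l:resample}. Define
\begin{align*}
A_g&=\{W(g)\in(0,\eta],\ W(g_j)\ge-b\text{ for all }j\le n\},\\
\mathcal L_g&=\{T(1,g)\le T(1,g')\text{ for all }g'\in G_n\cap B(g,k)\}.
\end{align*}
By \eqref{e:low} with $j=0$, we have $\sum_g\P(A_g)\le C$.

\subsection{The intensity of local minima}

\begin{lemma}\label{l:intensity}
There is an integrable $\F_K$-measurable $\lambda_K\ge0$, not depending on $x$ or $n$, such that
\[
\sum_g\P(A_g\cap\mathcal L_g\mid\F_K)=\lambda_Ke^x+o_K(1).
\]
The same holds without $\mathcal L_g$, with another variable $\lambda_K'$.
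\end{lemma}
\begin{proof}
Paths with no regeneration in $[K+12L,\,n-k-12L]$ contribute an amount exponentially small in $n$. Cut every other path at its first and last regeneration in this interval. This gives a long head, a run of steps and a long tail. We relax $A_g$ by imposing $W\ge-b$ within the run only at regenerations. By \eqref{e:low}, this changes the sum by at most $C\sum_{d_j\ge K}d_j^{-3/2}=o_K(1)$.

The edges of $B_K$ belong to the long head. By Lemma \ref{l:gate} and \eqref{e:word}, the event $\mathcal L_g$ is determined by the long tail. Fix the long head and long tail. Let $w,w'$ be their $W$-increments, $\Delta$ their total size, and $m$ the length left for the run. In the product formula, the run contributes the factor
\[
e^x\,n^{3/2}\int_I e^{y-b+w'}\,\Pi_m(b+w,dy).
\]
Here $I$ is the bounded interval of values $y$ for which $y-b+w'\in(0,\eta]$ and the barrier holds along the long tail.

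As $n\to\infty$ we have $\ep\sqrt n\to0$. So $w$, $w'$ and the endpoints of $I$ converge to limits that do not depend on $x$. The indicator of the barrier along the long head also converges almost everywhere, because $V(g_j)=-b$ has probability zero. By Lemma \ref{l:walk}(b), the factor above converges to $e^x$ times a quantity that does not depend on $x$. By Lemma \ref{l:walk}(a) it is bounded by a polynomial in $\Delta$. For fixed $K$, the size $\Delta$ has exponential tails, since the long head and long tail contain boundedly many segments. Dominated convergence now gives convergence of the conditional expectations in $L^1$.
\end{proof}

\begin{lemma}\label{l:positive}
Let $x=0$ and $\eta=1$. For some $b$ and some residue class, $\liminf_n\sum_g\P(A_g)>0$.
\end{lemma}
\begin{proof}
For one marked type, choose sets of heads and of tails with positive weight, fixed lengths and bounded sizes. Let $n$ be congruent to the sum of the two lengths. Let $A'_g$ be the event that $W(g)\in(0,1]$ and $W\ge-b'$ at all regenerations. For large $b'$, Lemma \ref{l:walk}(b) and Fatou's lemma give $\liminf_n\sum_g\P(A'_g)\ge2c>0$.

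Discard the part of $A'_g$ where $W(g_j)<-b'$ for some $j$ with $d_j>R$. Discard also the part where the set of all edges fails to be $R$-regular at $1$ or at $g$. By \eqref{e:low} and \eqref{e:irr}, for large $R$ this removes at most $c$ from the sum. On what remains, $|W(g_j)|\le CR^3$ whenever $d_j\le R$. So $A_g$ holds with $b=\max(b',CR^3)$.
\end{proof}

\subsection{Localization in a tube}
Let $r_j=\lceil(K+d_j)^{1/100}\rceil$ and $R_j=r_j^{1/4}$. The \emph{tube} $\cT=\cT(g)$ is the set of edges lying in some ball $B(g_j,r_j)$. Let $\cT'$ consist of $\cT$ and the edges of $B(g,\sqrt n)$. Let $\mathcal R_{\rm in}$ be the event that $\cT$ is $R_j$-regular at $g_j$ for every $j$. Let $\mathcal R_{\rm out}$ be the same event for the complement of $\cT$.

Let $\hat A_g$ be the intersection of $\mathcal R_{\rm in}$ with the event that $A_g$ holds and
\begin{equation}\label{e:repel}
W(g_j)\ge3r_j^4\qquad(K/2\le j\le n-K/2),
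\end{equation}
when passage times are computed using only the edges of $\cT$. Let $\hat{\mathcal L}_g$ be the event $\mathcal L_g$ computed using only $\cT'$. Thus $\hat A_g$ depends only on $\cT$, and $\hat{\mathcal L}_g$ only on $\cT'$.

\begin{lemma}\label{l:tube}
For large $K$ and then large $n$, on $\mathcal R_{\rm in}\cap\mathcal R_{\rm out}$ these restricted passage times equal the true ones. Moreover $\sum_g\P(\hat A_g)\le C$, and
\[
\sum_g\P(A_g\triangle\hat A_g)+\sum_g\P(\hat A_g\setminus\mathcal R_{\rm out})=o_K(1).
\]
\end{lemma}
\begin{proof}
Work on $\mathcal R_{\rm in}\cap\mathcal R_{\rm out}$. By Lemma \ref{l:pin}(b), the $\om$-geodesic from $1$ to $g_i$ has a vertex $v_j\in B(g_j,R_j)$ for each $j\le i$. We take $v_0=1$ and $v_i=g_i$. By Lemma \ref{l:pin}(a), its subpath between $v_j$ and $v_{j+1}$ has at most $CR_j^3$ edges, and so lies in $B(g_j,r_j)$. These subpaths cover the geodesic, which is therefore in $\cT$.

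For the geodesic to $g'\in B(g,k)$, the same argument applies up to $j=n-k-C_0$, by (H2). By Lemma \ref{l:pin}(a) the remaining part has length bounded in terms of $K$ and $k$. So this geodesic lies in $\cT'$ for large $n$.

By \eqref{e:low}, the part of $\sum_g\P(A_g)$ on which \eqref{e:repel} fails for the true passage times is at most $C\sum_{d_j\ge K/2}d_j^{48/100-3/2}=o_K(1)$. By \eqref{e:irr}, the part on which $\mathcal R_{\rm in}\cap\mathcal R_{\rm out}$ fails is at most $C\sum_je^{-cR_j}=o_K(1)$. Hence $\sum_g\P(A_g\setminus\hat A_g)=o_K(1)$.

Conversely, $\hat A_g\cap\mathcal R_{\rm out}\subset A_g$. The event $\mathcal R_{\rm out}$ is independent of $\hat A_g$, and by \eqref{e:bad} it has probability $1-o_K(1)$, uniformly in $g$. The remaining claims follow.
\end{proof}

\subsection{Resampling the tube}
Let $U=U(g)$ be the set of edges of $\cT'$ that are not in $B_K$. Let $\om^g$ be obtained from $\om$ by resampling the weights in $U$ independently. Then
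\begin{equation}\label{e:indep}
\text{given $\F_K$, $\om^g$ has the same law as $\om$ and is independent of $(\hat A_g,\hat{\mathcal L}_g)$.}
\end{equation}

Suppose that a self-avoiding path from $1$ has accumulated weight $t$ on reaching $v$. We call $\theta t-(\theta\alpha+\ep)|v|$ its \emph{excess} at $v$. In the environment $\om$, the excess is at least $W(v)$. A self-avoiding path from $1$ to $G_n$ is \emph{fast} if its final excess is at most $\eta$. A path \emph{touches} $U$ if it visits an endpoint of an edge of $U$.

\begin{lemma}\label{l:resample}
One can choose $k=k(K)$, not depending on $x$, and events $\mathcal C_g\subset\hat A_g\cap\mathcal R_{\rm out}$ with $\sum_g\P(\hat A_g\setminus\mathcal C_g)=o_K(1)$, such that on $\mathcal C_g$:
\begin{enumerate}
\item[(i)] every $\om$-fast path that touches $U$ ends in $B(g,k)$;
\item[(ii)] no $\om^g$-fast path touches $U$.
\end{enumerate}
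\end{lemma}
\begin{proof}
Call a path an \emph{escape} if, for some $j\le n-K/2$, it joins a vertex $v\in B(g_j,r_j)$ to $G_n$ and its weight $t$ satisfies
\[
\theta t-(\theta\alpha+\ep)(n-|v|)\le1-r_j^4 .
\]
Such a path meets the sphere of radius $n-|v|$ around $v$. By Lemma \ref{l:tail}(a), an i.i.d.\ environment contains an escape with probability at most $C\sum_jD^{r_j}e^{-r_j^4/2}=o_K(1)$.

Let $C_K$ be a constant specified below. Choose $k$ so large that, with probability at least $1-1/K$, no path of weight at most $C_K$ joins $B(g,K)$ to the complement of $B(g,k)$. Let $\mathcal C_g$ be the part of $\hat A_g\cap\mathcal R_{\rm out}$ on which:
\begin{itemize}
\item $\om$ has no such light path, and no escape, that avoids the edges of $\cT$;
\item $\om^g$ has no escape that avoids the edges of $\cT$ lying in $B_K$.
\end{itemize}
Each of these conditions is independent of $\hat A_g$. So $\sum_g\P(\hat A_g\setminus\mathcal C_g)=o_K(1)$, by Lemma \ref{l:tube}.

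Work on $\mathcal C_g$. For $v\in B(g_j,r_j)$, regularity gives $T(g_j,v)\le r_j^3$. By \eqref{e:repel},
\begin{equation}\label{e:high}
W(v)\ge2r_j^4\qquad\text{for }v\in B(g_j,r_j),\quad K/2\le j\le n-K/2 .
\end{equation}
Let $\gamma$ be a fast path, in either environment, that touches $U$, and let $z$ be the first vertex at which it does so. Up to $z$, its weights are the same in both environments.

We claim that $z\notin B(g,\sqrt n)$. Otherwise this initial part avoids $B(g_j,r_j)$ for $j=\lfloor n/2\rfloor$. By (H2) and Lemma \ref{l:floyd}, it then has at least $\exp(cn^{1/100})$ edges. By regularity at $1$, it is too heavy to be part of a fast path.

So $|z|\ge K$, and $z\in B(g_j,r_j)$ for some $j\in[K/2,n-K/2]$. By \eqref{e:high}, the excess at $z$ is at least $2r_j^4$. Suppose that $\gamma$ visits, at or after $z$, a vertex $v\in B(g_i,r_i)\cap B_K$. Then $|v|\le|z|$ and $i\le2K$. Hence, for large $K$,
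\begin{equation}\label{e:return}
\text{the excess at $v$ is at least }2r_j^4\ge r_i^4 .
\end{equation}

For (ii), let $v$ be the last such vertex, or let $v=z$ if there is none. The part of $\gamma$ after $v$ is an escape in $\om^g$ that avoids the edges of $\cT$ in $B_K$. This is impossible on $\mathcal C_g$.

For (i), let $v\in B(g_i,r_i)$ be the last vertex of $\gamma$ in the union of the balls forming the tube. The rest of $\gamma$ avoids $\cT$. If $i\le n-K/2$, the rest is an escape, by \eqref{e:return} when $|v|\le K$ and by \eqref{e:high} otherwise. So $i>n-K/2$, and $v\in B(g,K)$. Since $W(v)\ge-b-Cr_i^3$, the rest of $\gamma$ has weight at most a constant $C_K$ that depends only on $K$ and $b$. It therefore stays in $B(g,k)$.
\end{proof}

\subsection{Proof of Theorem \ref{t:front}}

\emph{Step 1: a difference equation.} On $\mathcal C_g$, we claim that $g$ minimizes $T(1,\cdot)$ over $G_n$ if and only if $\hat{\mathcal L}_g$ holds and $M_n(\om^g)\ge x+W(g)$. Indeed, $\hat{\mathcal L}_g$ and $\mathcal L_g$ agree on $\mathcal C_g$, and any path to $G_n$ of weight less than $T(1,g)$ is fast. If such a path exists in $\om^g$, then by (ii) it has the same weight in $\om$. If it exists in $\om$ and $\mathcal L_g$ holds, then by (i) it does not touch $U$, so it has the same weight in $\om^g$.

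The condition on $\om^g$ is implied by $M_n(\om^g)>x+\eta$, and it implies $M_n(\om^g)>x$. The minimizer is almost surely unique. If $M_n\in(x,x+\eta]$, the minimizer $g$ satisfies $A_g$, except on the event in Lemma \ref{l:tail}(b). We sum over $g$, and use \eqref{e:indep} and Lemmas \ref{l:intensity}, \ref{l:tube} and \ref{l:resample}. This gives
\begin{equation}\label{e:ode}
\lambda_Ke^xF_n(x+\eta)-\mathrm{Err}\ \le\ F_n(x)-F_n(x+\eta)\ \le\ \lambda_Ke^xF_n(x)+\mathrm{Err},
\end{equation}
where $\mathrm{Err}\ge0$ and $\lim_{b\to\infty}\limsup_{K\to\infty}\limsup_{n\to\infty}\E\,\mathrm{Err}=0$.

\emph{Step 2: convergence.} For a large integer $q$, take $\eta=1/q$ and the grid $x_j=-q+j\eta$ in $[-q,q]$. Choose $b$, and then $K=K_q\ge q$, so that the errors at all grid points have total mean at most $1/q$ for large $n$. Put $\mu_j=\lambda_Ke^{x_j}$ and $Z^{(q)}=\lambda_K/\eta$. Iterating \eqref{e:ode} gives, up to this total error,
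\[
F_n(-q)\prod_{j<J}(1-\mu_j)_+\ \le\ F_n(x_J)\ \le\ \prod_{j<J}(1+\mu_j)^{-1}.
\]
By Lemma \ref{l:tail}(a), $\E F_n(-q)\ge1-Ce^{-q/2}$.

Fix $x$, let $x_J$ be within $\eta$ of $x$, and put $\mu=\sum_{j<J}\mu_j$. Then $\mu=(1+o(1))Z^{(q)}e^x$ as $q\to\infty$, and $\max_{j<J}\mu_j\le2\eta\mu$. If $\mu\le q^{1/3}$, both products are $e^{-\mu}+O(q^{-1/3})$. Otherwise both are at most $1/(1+\mu)\le q^{-1/3}$. By monotonicity of $F_n$, it follows that
\[
\lim_{q\to\infty}\limsup_{n\to\infty}\E\big|\P(M_n>x\mid\F_{K_q})-\exp(-Z^{(q)}e^x)\big|=0 .
\]
Let $F$ be any weak $L^2$ limit point of $1_{\{M_n>x\}}$ along the residue class $i$. The last display remains true with $\E[F\mid\F_{K_q}]$ in place of the conditional probability. By martingale convergence, $\exp(-Z^{(q)}e^x)\to F$ in $L^1$. So $Z^{(q)}$ converges in probability to some $Z_i\in[0,\infty]$, and $F=\exp(-Z_ie^x)$. This proves the convergence. Letting $x\to-\infty$ and using Lemma \ref{l:tail}(a) shows that $Z_i<\infty$ almost surely.

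\emph{Step 3: positivity.} Take $x=0$ and $\eta=1$, with $b$ and the residue class $i$ from Lemma \ref{l:positive}. On $\mathcal C_g\cap\{M_n(\om^g)>1\}$, the geodesic to $g$ is fast, and every $\om$-fast path ends in $B(g,k)$. At most $|B_k|$ points $g$ can have both properties. Hence, by \eqref{e:indep},
\[
|B_k|\,\P(M_n\le1)\ \ge\ \E[\lambda'_KF_n(1)]-o_K(1).
\]
By Lemmas \ref{l:intensity} and \ref{l:positive}, $\E\lambda_K'\ge c>0$ for all large $K$. If $Z_i=0$ almost surely, then for fixed $K$ the left side tends to $0$ and $F_n(1)\to1$ in probability. This is a contradiction for large $K$. So $\P(Z_i>0)>0$.

For $g\in G$ and $j\ge|g|$ we have $T(1,G_n)\le T(1,g)+T(g,gG_{n+j})$. So $M_n(\om)-M_{n+j}(g^{-1}\om)$ is bounded above by a finite random variable that does not depend on $n$. Pass to weak limits on the events where this variable is bounded. For every class $l$, we find that almost surely
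\[
Z_{l+j}(g^{-1}\om)>0\quad\Longrightarrow\quad Z_l(\om)>0 ,
\]
with indices modulo $p$. Since $j$ is arbitrary modulo $p$, the events $\{Z_l>0\}$ all coincide and are $G$-invariant, up to null sets. By ergodicity they have probability one. \qed

\section{Rigidity of the velocity}\label{s:rigid}

Let $\bar T=\E T$. The velocity in a direction $\xi\in\partial G$ is $v(\xi)=\lim\bar T(1,x_n)/n$, along a word geodesic ray $(x_n)$ from $1$ to $\xi$, when the limit exists. For $g$ of infinite order, put $\bar\ell(g)=\lim\bar T(1,g^k)/k$ and $\ell(g)=\lim|g^k|/k$. The velocity at the attracting fixed point of $g$ exists and equals $\bar\ell(g)/\ell(g)$.

\begin{theorem}\label{t:rigid}
If the velocity takes the same value at all attracting fixed points, then $G$ is virtually free.
\end{theorem}

The velocity is $G$-invariant and the action on $\partial G$ is minimal. So the hypothesis holds whenever $v$ exists and is continuous on $\partial G$.

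\begin{proof}
Let $R_o$ be the least integer $R\ge2$ for which the set of all edges is $R$-regular at $o$. It has moments of all orders. By Lemma \ref{l:pin}(b),
\begin{equation}\label{e:rough}
0\le T(y,o)+T(o,z)-T(y,z)\le CR_o^3\qquad\text{if }(y|z)_o\le C_0 .
\end{equation}
Suppose that, along some word geodesic, $\pi(y),\pi(y')\le i$ and $\pi(z),\pi(z')\ge i+m$, with $m$ large. By \eqref{e:rough}, the quantity $T(y,z)+T(y',z')-T(y,z')-T(y',z)$ is bounded in $L^2$. By Lemma \ref{l:gate} it vanishes when a gate separates the two pairs. Its mean is therefore $O(e^{-cm})$.

Put $\beta(y,z)=\bar T(1,y)+\bar T(1,z)-\bar T(y,z)$. Taking $y'=1$ and the geodesic from $1$ to $z$, we see that $|\beta(y,z)-\beta(y,z')|$ is small whenever $(z|z')_1-(y|z)_1$ is large. So $\beta$ extends continuously to pairs of distinct boundary points. We may assume $C_0$ so large that \eqref{e:rough} applies to all three sides at the center of a triangle. Since $\bar T\ge cd-C$ by \eqref{e:bad}, this gives $\beta(y,z)\ge c(y|z)_1-C$.

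Let $\xi,\xi',\zeta,\zeta'\in\partial G$, with $\{\xi,\xi'\}$ disjoint from $\{\zeta,\zeta'\}$. Pairs of fixed points are dense in $\partial G\times\partial G$. So there are sequences of elements with $g\to\xi$, $g^{-1}\to\zeta$ and $g'\to\xi'$, $g'^{-1}\to\zeta'$. Since $(g|g^{-1})_1$ stays bounded, $g^k\to\xi$ uniformly in $k\ge1$. From the identity $\bar T(1,g^{k+1})=\bar T(1,g)+\bar T(1,g^k)-\beta(g^{-1},g^k)$ we get
\[
\bar\ell(g)=\bar T(1,g)-\beta(\zeta,\xi)+o(1).
\]
The same applies to $g'$, and to $gg'$, for which $gg'\to\xi$ and $(gg')^{-1}\to\zeta'$. Also $\bar T(1,gg')=\bar T(1,g)+\bar T(1,g')-\beta(\zeta,\xi')+o(1)$. Therefore
\[
\bar\ell(g)+\bar\ell(g')-\bar\ell(gg')\longrightarrow\beta(\zeta,\xi')+\beta(\zeta',\xi)-\beta(\zeta,\xi)-\beta(\zeta',\xi').
\]
The numbers $\ell(g)$ are rationals with a common denominator \cite[III.$\Gamma$.3.17]{BH}. Under our hypothesis, the left side thus lies in a fixed discrete subgroup of $\R$. Hence $\xi\mapsto\beta(\zeta,\xi)-\beta(\zeta',\xi)$ is locally constant on $\partial G\setminus\{\zeta,\zeta'\}$. It also tends to infinity as $\xi\to\zeta$.

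Suppose that $\partial G$ is not totally disconnected. Then it contains a nondegenerate continuum $\mathcal K\ne\partial G$. Choose distinct $\zeta,\xi_0\in\mathcal K$, and $\zeta'\notin\mathcal K$. By the boundary bumping theorem, $\xi_0$ is joined by continua in $\mathcal K\setminus\{\zeta\}$ to points arbitrarily close to $\zeta$. This contradicts the previous paragraph. So $\partial G$ is totally disconnected, and $G$ is virtually free \cite[Chapter 7]{GH}.
\end{proof}

\section{Discussion and Future Directions}\label{s:future}

Theorem \ref{t:front} describes the first point of $G_n$ to be reached. We have not identified $Z_i$ as the limit of a derivative martingale, nor the optimal period.

\begin{qn}
Do the early arrival times on $G_n$, together with their directions, converge to a decorated Poisson process driven by a random measure on $\partial G$? Can one take $p=1$ when $G$ is one-ended?
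\end{qn}

For very light tails, the last point of $G_n$ to be reached should be governed by $\Phi$ at negative $\theta$. For exponential weights, vertices surrounded by heavy edges compete with this mechanism.

\begin{qn}
What is the limit law of $\max_{g\in G_n}T(1,g)$?
\end{qn}

The variance estimate in Section \ref{s:volume} needs only a purely exponential upper bound on $\E N(t)$, so the volume theorem may hold much more widely.

\begin{qn}
Does Theorem \ref{t:volume} hold for all finitely generated acylindrically hyperbolic groups?
\end{qn}

\appendix
\section{Proof of Lemma \ref{l:walk}}\label{s:app}

The argument is classical when $\ell\equiv1$ and $\ep=0$; compare the recursion in \cite{VW}. We have $\Pi_m=0$ unless the period of $\ell$ divides $m$. After rescaling lengths, we may assume that this period is $1$.

\emph{A local limit theorem.} Let
\[
b_j=\sum_{k\ge1}\frac jk\,P(J_k=j,\ X_1+\dots+X_k\in\cdot\,),\qquad f(z,t)=E[z^\ell e^{itX}].
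\]
The Fourier transforms satisfy $\sum_j\hat b_j(t)z^j=z\,\partial_zf/(1-f)$. Since $X$ has no atoms, $|f(z,t)|<1$ for $|z|\le1$ and real $t\ne0$. As $f$ is analytic in $z$ beyond the unit disc, $\hat b_j(t)$ decays exponentially in $j$, uniformly on compact subsets of $\R\setminus\{0\}$.

For small $t$, the function $1-f$ has exactly one zero $z(t)$ in a disc of radius slightly larger than $1$, and this zero is simple. Since $EX=0$, we have $\log z(t)=\sigma^2t^2/2+o(t^2)$, with $\sigma^2=EX^2/E\ell>0$. The residue theorem gives $\hat b_j(t)=z(t)^{-j}+O(e^{-cj})$. Fourier inversion against test functions with compactly supported transform, as in the proof of the classical local limit theorem, now gives
\begin{equation}\label{e:llt}
\sup_yb_j([y,y+1])\le Cj^{-1/2},\qquad\sqrt j\,b_j(y_j+\cdot\,)\to c\,\mathrm{Leb}\ \text{ vaguely if }y_j=o(\sqrt j).
\end{equation}

\emph{Walks that stay positive.} Let $u_m=\sum_{k\ge0}P(J_k=m,\ S_1,\dots,S_k>0,\ S_k\in\cdot\,)$, so that $u_0=\delta_0$. By duality, $\sum_mu_m$ is the renewal measure of the ascending ladder heights. Since $P(X-\ep\ell>c)\ge c$ for small $|\ep|$,
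\begin{equation}\label{e:ladder}
\sum_mu_m([0,y])\le C(1+y).
\end{equation}
For $0<z<1$, apply the Spitzer--Baxter identity \cite[Chapter XVIII]{Fel} to the defective step law $E[z^\ell;\,X-\ep\ell\in\cdot\,]$. It gives
\[
\sum_mz^m\hat u_m(t)=\exp\sum_{k\ge1}\frac1kE\big[z^{J_k}e^{itS_k};\,S_k>0\big].
\]
Let $b_j^+$ be the restriction of $b_j(\ep j+\cdot\,)$ to $(0,\infty)$. Differentiating in $z$ yields
\begin{equation}\label{e:rec}
m\,u_m=\sum_{j=1}^mb_j^+*u_{m-j}.
\end{equation}
By \eqref{e:llt}, $m\,u_m([0,y])\le C(1+y)\sum_jj^{-1/2}u_{m-j}([0,y])$. With \eqref{e:ladder} this gives $u_m([0,y])\le C(1+y)^2/m$. Insert this bound for $j<m/2$, and use \eqref{e:ladder} for $j\ge m/2$. The result is
\begin{equation}\label{e:u}
u_m([0,y])\le C(1+y)^3(m+1)^{-3/2}.
\end{equation}

Now multiply \eqref{e:rec} by $\sqrt m$, and let $m\to\infty$ with $\ep\sqrt m\to0$. By \eqref{e:u}, the terms $j<m/2$ contribute $O(m^{-1/2})$ on compact sets. For the other terms use \eqref{e:llt} and dominated convergence. We get
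\[
m^{3/2}u_m\to\bar u:=c\,\mathsf U([0,y])\,dy\quad\text{vaguely},
\]
where $\mathsf U=\sum_iu_i$ is computed at $\ep=0$. The only atom of $\mathsf U$ is at $0$. The same statements hold for the walk $-S$; denote the corresponding measures by $u_m^-$, $\mathsf U^-$ and $\bar u^-$.

\emph{Conclusion.} Split the walk at its almost surely unique minimum, and reverse the first part. This gives
\[
\Pi_m(y,I)=\sum_{i=0}^m\iint1\{s\le y,\ y-s+s'\in I\}\,u_i^-(ds)\,u_{m-i}(ds').
\]
Part (a) follows from \eqref{e:u}. The same bound shows that, after multiplication by $m^{3/2}$, the terms with $\min(i,m-i)\ge R$ contribute $O(R^{-1/2})$ for bounded $y$ and $I$. So in (b) the limit is the same integral taken against $\mathsf U^-\otimes\bar u+\bar u^-\otimes\mathsf U$. For $y>0$, this measure does not charge the line $\{s=y\}$ or any line on which $s'-s$ is constant. This justifies the passage to the limit and shows that the limit has no atoms. The atoms of $\mathsf U^-$ and $\mathsf U$ at $0$ show that it charges every interval in $(y,\infty)$ and in $(0,y)$, respectively. \qed

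\end{document}
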